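\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dee}{\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Almost Sure Uniqueness in Electrical Impedance Tomography with Rough Gaussian Priors}
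\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Calder\'on's problem of recovering a conductivity from boundary measurements, in dimension $d\ge3$, when the log-conductivity is drawn from a Gaussian prior. Uniqueness is known for conductivities with about three quarters of a derivative, and fails for bounded measurable ones. Samples from many standard priors, including those with exponential covariance, fall between these classes. We prove that uniqueness holds almost surely under every Whittle--Mat\'ern prior with continuous samples, however small their H\"older exponent. More precisely, we exhibit one set of conductivities which has full measure under all these priors, and on which the Dirichlet-to-Neumann map determines the conductivity with logarithmic stability. The proof has two parts. The first shows that a Carleman estimate with linear weights and any polynomial loss implies stability. The second shows that rough Gaussian samples satisfy such an estimate. It follows that, for a fixed prior and a truth drawn from it, the posterior contracts at a logarithmic rate as the noise vanishes. We also obtain identifiability and consistency for piecewise continuous priors, in which rough fields occupy inclusions of unknown geometry.
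\end{abstract}

\section{Introduction}

\subsection{Context and Literature Review}

In the Bayesian approach to an inverse problem, the prior selects among the many fields that fit noisy data. One hopes that this choice ceases to matter as the data improve. That can only happen if exact data determine the field, at least for the fields which the prior produces.

Dunlop and Stuart \cite{DS} formulate groundwater flow and electrical impedance tomography (EIT) with priors built from Gaussian fields and finitely many geometric parameters, and characterise the maximum a posteriori (MAP) estimators. They require only that the fields be continuous, and their experiments use fields with critical H\"older exponents $0.4$ and $0.8$. These experiments, for groundwater flow, show many competing modes. The authors point out that this may persist as the noise vanishes, because identifiability is not known. Here we study the identifiability question for EIT, where it is open for rough priors even without interfaces.

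The deterministic question is due to Calder\'on \cite{Ca}. In the plane every bounded measurable conductivity is determined \cite{AP}. For $d\ge3$, uniqueness was proved for smooth conductivities in \cite{SU}, with logarithmic stability in \cite{Al}, and for Lipschitz conductivities in \cite{HT,CR}. Very recently Liu \cite{Liu} treated H\"older exponents above $0.8146\ldots$ for $d=3$. Chen, Jiang, Liu and Tao \cite{CJLT} treated $W^{1,2}$, and $W^{t,p}$ with $t-d/p>\sqrt3-1$, and announced the threshold $11/16$ for $d=3$. Some regularity is necessary: uniqueness fails for bounded measurable conductivities \cite{OA1}, and in $W^{t,p}$ whenever $tp<1/2$ \cite{CJLT}.

A Gaussian field with exponential covariance belongs to $W^{t,p}$ only for $t<1/2$. None of these uniqueness theorems applies to it, or to any rougher field. The statistical theory has a similar restriction: the contraction rates of Abraham and Nickl \cite{AN} concern smooth conductivities, and smooth priors which are rescaled with the noise level.

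We show that randomness can take the place of smoothness. To our knowledge this is the first uniqueness theorem for $d\ge3$ which covers Gaussian samples of arbitrarily low H\"older regularity.

\subsection{Mathematical Setting}

Let $D\subset\R^d$, $d\ge3$, be a bounded connected Lipschitz domain. A conductivity is a measurable function $\gamma$ on $D$ with positive upper and lower bounds. Its Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\partial D)\to H^{-1/2}(\partial D)$ is defined by
\[
\langle\Lambda_\gamma v,\varphi\rangle=\int_D\gamma\nabla v\cdot\nabla\varphi ,
\]
where $v,\varphi\in H^1(D)$, $\nabla\cdot(\gamma\nabla v)=0$, and traces are understood on the left. We write $\|\cdot\|_*$ for the operator norm between these two spaces.

Let $W$ be white noise on $\R^d$. The Whittle--Mat\'ern field with amplitude $\varsigma\ge0$, length scale $l>0$ and smoothness $s>d/2$ is
\begin{equation}\label{eq:wm}
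u=\varsigma\,(l^{-2}-\Delta)^{-s/2}W .
\end{equation}
The condition $s>d/2$ is exactly the condition for continuous samples. If $s-d/2\le1$, then $s-d/2$ is their critical H\"older exponent. The exponential covariance corresponds to $s-d/2=1/2$.

\begin{theorem}[Almost sure uniqueness]\label{thm:main}
There is a Borel set $\cT\subset C(\overline D)$ of conductivities with the following properties.
\begin{enumerate}[(i)]
\item If $\gamma_1,\gamma_2\in\cT$ and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\item Let $u$ be any field \eqref{eq:wm} with $s>d/2$. Almost surely, $e^{u+m}\in\cT$ for every $m\in C^2(\R^d)$.
\end{enumerate}
\end{theorem}

The two conductivities in (i) need not be independent, and need not come from the same prior. This matters because the truth and a posterior sample are strongly dependent.

\subsection{Our Contribution}

\begin{enumerate}[(i)]
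\item We prove logarithmic stability for H\"older conductivities, of any exponent, which satisfy a Carleman estimate with polynomial loss (Theorem \ref{thm:stab}).
\item We prove this Carleman estimate almost surely for a class of isotropic Gaussian fields containing all fields \eqref{eq:wm} (Theorem \ref{thm:random}). Together with (i) this gives Theorem \ref{thm:main}.
\item We deduce that inclusions in a known background, and the rough fields inside them, are identifiable (Theorem \ref{thm:incl}).
\item We deduce consistency of the posterior for these priors, with a logarithmic rate in the case of a single field (Theorem \ref{thm:post}).
\end{enumerate}

\subsection{Structure of the Paper}

\begin{itemize}
\item Section \ref{sec:fwd} defines $\cT$ and states the stability theorem.
\item Section \ref{sec:prior} describes the priors and states the almost sure results.
\item Section \ref{sec:post} treats the posterior distribution.
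\item Section \ref{sec:concl} discusses what remains open.
\item Section \ref{sec:app} contains the proofs.
\end{itemize}

\section{The Forward Problem}\label{sec:fwd}

\subsection{Tempered Conductivities}

For a bounded function $\psi$ on $D$ put
\[
\|v\|_\psi^2=\int_De^{-2\psi}\big(v^2+|\nabla v|^2\big).
\]
For $\rho\in\R^d$ we write $\|v\|_\rho$ when $\psi(y)=\rho\cdot y$.

\begin{definition}
Let $\beta\in(0,1)$ and $K,M\ge1$. The class $\cT(\beta,K,M)$ consists of all $\gamma\ge1/K$ with $\|\gamma\|_{C^{0,\beta}(\overline D)}\le K$ such that, for all $\rho\in\R^d$ and $w\in H^1_0(D)$,
\begin{equation}\label{eq:carl}
\|w\|_{-\rho}\le K(1+|\rho|)^M\sup\Big\{\int_D\gamma\nabla w\cdot\nabla v\;:\;v\in H^1(D),\ \|v\|_\rho\le1\Big\}.
\end{equation}
The union of these classes is denoted by $\cT$, and its elements are called \emph{tempered}.
\end{definition}

Each class is compact in $C(\overline D)$, any two lie in a third, and countably many cover $\cT$. In particular $\cT$ is Borel. The estimate \eqref{eq:carl} passes to subdomains, on extending $w$ by zero.

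By the Hahn--Banach theorem, \eqref{eq:carl} has a dual form. If $\ell$ is a linear functional on $H_0^1(D)$ with $|\ell(w)|\le\|w\|_{-\rho}$, there is $v\in H^1(D)$ such that
\begin{equation}\label{eq:solve}
\int_D\gamma\nabla v\cdot\nabla w=\ell(w)\quad\text{for all }w\in H_0^1(D),\qquad\|v\|_\rho\le K(1+|\rho|)^M .
\end{equation}

\subsection{Stability}

\begin{theorem}\label{thm:stab}
There are $c=c(\beta)>0$ and $C=C(D,\beta,K,M)$ such that, for $\gamma_1,\gamma_2\in\cT(\beta,K,M)$ and $0<\eps<1/2$,
\[
\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_*\le\eps\quad\Longrightarrow\quad\|\gamma_1-\gamma_2\|_{L^\infty(D)}\le C|\log\eps|^{-c}.
\]
\end{theorem}

Letting $\eps\to0$ gives Theorem \ref{thm:main}(i). Smooth conductivities are tempered, with uniform constants (Theorem \ref{thm:random}). Mandache's examples \cite{Ma} therefore show that the modulus is optimal apart from the value of $c$.

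The proof does not use the asymptotics of complex geometrical optics solutions, which is why any loss $M$ is allowed. We study the map $T$ which sends a $\gamma_1$-solution to the $\gamma_2$-solution with the same boundary values. If the data agree, $T$ is polynomially bounded for linear weights. A decomposition in the spirit of Ehrenpreis's fundamental principle \cite{Eh} then shows that $T$ behaves like a differential operator of finite order. So does $T^{-1}$, and a blow-up argument forces the order to be zero. Since $T$ fixes constants, it is the identity.

The idea of localising such a correspondence between solutions is also used in \cite{CJLT2}, where it is carried out by continuing a mixed Green kernel; see also \cite{LLS,OA2} for the smooth anisotropic problem.

\section{Prior Modelling}\label{sec:prior}

\subsection{Priors for the Fields}

\begin{assumptions}\label{ass:field}
On $D$ we have $u=\kappa*W+m$, where
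\begin{enumerate}[(i)]
\item $\kappa$ is radial, compactly supported and smooth away from the origin, and for some $\alpha\in(0,1)$
\[
|\nabla^i\kappa(x)|\le C|x|^{\alpha-d/2-i},\qquad i=0,1,2;
\]
\item $m$ is a random element of $C^2(\R^d)$, which may depend on $W$.
\end{enumerate}
\end{assumptions}

\begin{example}\label{ex:wm}
The field \eqref{eq:wm} is the convolution of $W$ with a Bessel kernel. Multiplying this kernel by a radial cutoff equal to one near the origin gives a kernel satisfying (i), for any $0<\alpha<\min\{1,s-d/2\}$. The remainder is a Schwartz function, and contributes a smooth field to $m$.
\end{example}

\begin{theorem}\label{thm:random}
Let $\kappa$ satisfy Assumptions \ref{ass:field}(i) and let $0<\beta<\alpha$. Almost surely, for every $m\in C^2(\R^d)$ there is $K<\infty$ such that $\exp(\kappa*W+m)\in\cT(\beta,K,2)$. If $\kappa=0$, then $K$ is uniform over bounded sets of $m$.
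\end{theorem}

With Example \ref{ex:wm} this gives Theorem \ref{thm:main}(ii).

The mechanism is as follows. Conjugating the Laplacian by $e^{\rho\cdot x}$ gives a symbol which vanishes on a sphere in the hyperplane $\rho^\perp$. On a torus, the frequency lattice can be shifted off that hyperplane, as in H\"ahner \cite{Ha}. A rough field is too large to be treated by a Neumann series, and it may displace the sphere by many lattice spacings. However, the inverse of the conjugated operator concentrates around a Fourier multiplier, and isotropy keeps the singular set of this multiplier within the same hyperplane.

We smooth the conductivity before the Liouville transform, as in \cite{PPU}. The continuity argument is modelled on proofs of local laws for random matrices \cite{EY}. Concentration comes from the Maurey--Pisier rotation \cite{Pi} and the noncommutative Khintchine inequality \cite{LPP}; the latter was applied to random Schr\"odinger operators in \cite{BDH}.

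\subsection{Priors with Geometric Parameters}

We next consider the construction of \cite{DS} in the case of inclusions in a known medium.

\begin{assumptions}\label{ass:geo}
The boundary $\partial D$ is connected, and $\gamma_0$ is a known Lipschitz conductivity.
\begin{enumerate}[(i)]
\item For each $a$ in a Borel set $S\subseteq\R^k$, the sets $A_1(a),\dots,A_N(a)$ are Lipschitz domains with disjoint closures in $D$. They depend continuously on $a$ with respect to the volume of the symmetric difference. Their union $A(a)$ determines $a$, and $D\setminus\overline{A(a)}$ is connected.
\item The parameter $a$ has an arbitrary law on $S$. It is independent of the fields $u_1,\dots,u_N$, each of which is the sum of a fixed $C^2$ function and a field \eqref{eq:wm} with $\varsigma>0$.
\item The conductivity equals $e^{u_i}$ on $A_i(a)$, and $\gamma_0$ elsewhere.
\end{enumerate}
\end{assumptions}

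\begin{theorem}\label{thm:incl}
Under Assumptions \ref{ass:geo}, the map $(a,\gamma)\mapsto\Lambda_\gamma$ is injective on a set of full prior measure.
\end{theorem}

The interfaces are found by the singular solutions of Isakov \cite{Is}, in the form used by Ikehata \cite{Ik}. The new part is the recovery of the fields inside them.

\section{The Posterior Distribution}\label{sec:post}

We draw the true state $z$ from the prior. Under Assumptions \ref{ass:field} the state is $z=\gamma=e^u\in C(\overline D)$. Under Assumptions \ref{ass:geo} it is $z=(a,\gamma)\in\R^k\times L^1(D)$. The posterior $\mu^y$ is the conditional law of $z$ given the data $y$, and $B^\delta(z)$ is the ball of radius $\delta$ in the state space. Limits in probability refer to the joint law of the truth and the noise.

\begin{theorem}[Consistency]\label{thm:post}
\mbox{}
\begin{enumerate}[(i)]
\item Let Assumptions \ref{ass:field} hold, and let $y=\Lambda_\gamma+\eps\eta$. Here $\eta$ is a random operator, independent of $\gamma$, with measurable matrix entries and $\|\eta\|_*<\infty$. There is $c=c(\alpha)>0$ such that, with $\delta=|\log\eps|^{-c}$, we have $\mu^y(B^\delta(z))\to1$ in probability as $\eps\to0$.
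\item Let Assumptions \ref{ass:field} or \ref{ass:geo} hold. Let $\mathcal G_1,\mathcal G_2,\dots$ be real Borel functions of the state which together determine $\Lambda_\gamma$, for example its matrix entries in a basis. Let
\[
y_j=\mathcal G_j(z)+\eps\eta_j,\qquad j=1,\dots,J,
\]
with independent standard normal noise. Then for every $\delta>0$ we have $\mu^y(B^\delta(z))\to1$ in probability as $\eps\to0$ and $J\to\infty$.
\end{enumerate}
\end{theorem}

The passage from identifiability to (ii) is a version of Doob's theorem \cite{Do}. In \cite{DS}, MAP estimators are defined through the centres of the most probable balls of radius $\delta$. At the radii above, these centres converge to the truth.

\begin{corollary}
In either part of Theorem \ref{thm:post}, with probability tending to one, every $\hat z$ such that $\mu^y(B^\delta(\hat z))\ge\frac12\sup_{z'}\mu^y(B^\delta(z'))$ lies within $2\delta$ of $z$.
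\end{corollary}

\begin{proof}
If $\mu^y(B^\delta(z))>2/3$, then $\mu^y(B^\delta(\hat z))>1/3$, so the two balls meet.
\end{proof}

\section{Conclusions and Future Work}\label{sec:concl}

Although Calder\'on's problem lacks uniqueness at low regularity, it is almost surely uniquely solvable under every continuous Whittle--Mat\'ern prior. For these priors, the total posterior mass of all modes away from the truth tends to zero with the noise.

Our results have three limitations. First, they use measurements on the whole boundary. Second, the rough part of the field must be stationary and isotropic. For this reason we do not cover an unknown rough background surrounding an inclusion, or covariance operators with boundary conditions on $\partial D$ itself. Third, the truth is drawn from the prior, and we make no claim about minimisers of the Onsager--Machlup functional. These lie in a null set of the prior, and we have no control of the constant $K$ along them as the noise vanishes. Whether they converge to a rough truth is a natural next question.

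\section{Appendix}\label{sec:app}

After a dilation we assume $D\subset B(0,1)$. We use Caccioppoli's inequality and the interior $C^{1,\beta}$ Schauder estimates \cite{GT} without further reference.

\subsection{Results From Section \ref{sec:fwd}}

Let $\gamma_1,\gamma_2\in\cT(\beta,K,M)$ with $\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_*\le\eps$, and extend both to $\R^d$ with the same pointwise and H\"older bounds. Constants depend only on $D,\beta,K,M$. Put $L=\frac12\log(1/\eps)$, which we may assume is large.

Let $\cS_j\subset H^1(D)$ be the space of solutions of $\nabla\cdot(\gamma_j\nabla v)=0$. Let $T:\cS_1\to\cS_2$ be the bijection which preserves boundary values. Write $w_v=Tv-v\in H_0^1(D)$, extended by zero. Then $w_v=0$ for constant $v$, and
\begin{equation}\label{eq:w}
\int_D\gamma_2\nabla w_v\cdot\nabla\varphi=\int_D(\gamma_1-\gamma_2)\nabla v\cdot\nabla\varphi+\langle(\Lambda_{\gamma_2}-\Lambda_{\gamma_1})v,\varphi\rangle,\qquad\varphi\in H^1(D).
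\end{equation}

In the next two lemmas $|x|\le2$, $\tau\ge1$ and $\psi(y)=\tau|y-x|_\infty$.

\begin{lemma}\label{lem:local}
If $\tau\le L$, then $\|Tv\|_\psi\le C\tau^{2M+2}\|v\|_\psi$ for $v\in\cS_1$. The same holds for $T^{-1}$ on $\cS_2$.
\end{lemma}

\begin{proof}
Here and in the next proof, $\|\cdot\|_\rho$ refers to the weight $\rho\cdot(y-x)$. This multiplies $\|\cdot\|_{\pm\rho}$ by reciprocal constants, so \eqref{eq:carl} and \eqref{eq:solve} are unchanged. The right side of \eqref{eq:w} is at most $C(1+\eps e^{2|\rho|})\|v\|_\rho\|\varphi\|_{-\rho}$. Hence \eqref{eq:carl} for $\gamma_2$ gives
\begin{equation}\label{eq:lin}
\|Tv\|_\rho\le C\tau^M\|v\|_\rho,\qquad|\rho|\le\tau .
\end{equation}

We now split $v$ into solutions adapted to linear weights. Let $\rho_1,\dots,\rho_{2d}$ be the vectors $\pm\tau\be_k$, so that $\psi=\max_i\rho_i\cdot(y-x)$. Put
\[
\chi_i=\frac{e^{2\rho_i\cdot(y-x)}}{\sum_je^{2\rho_j\cdot(y-x)}} .
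\]
Then
\[
\sum_i\chi_i=1,\qquad\chi_i\le e^{\rho_i\cdot(y-x)-\psi},\qquad\nabla\chi_i=2\sum_j\chi_i\chi_j(\rho_i-\rho_j).
\]
Since $v\in\cS_1$, we have for $w\in H_0^1(D)$
\[
\int\gamma_1\nabla(\chi_iv)\cdot\nabla w=\int\gamma_1\nabla\chi_i\cdot(v\nabla w-w\nabla v)=\sum_j\ell_{ij}(w),
\]
where
\[
\ell_{ij}(w)=2\int\gamma_1\chi_i\chi_j(\rho_i-\rho_j)\cdot(v\nabla w-w\nabla v)=-\ell_{ji}(w).
\]
For every $\rho$ on the segment $[\rho_i,\rho_j]$ we have $\chi_i\chi_j\le\min\{\chi_i,\chi_j\}\le e^{\rho\cdot(y-x)-\psi}$. Thus $|\ell_{ij}(w)|\le C\tau\|v\|_\psi\|w\|_{-\rho}$. By \eqref{eq:solve} there are solutions $v_{ij}^\rho=-v_{ji}^\rho$ of the equation with source $\ell_{ij}$, with $\|v_{ij}^\rho\|_\rho\le C\tau^{M+1}\|v\|_\psi$. Now
\[
v=\sum_i\Big(\chi_iv-\sum_jv_{ij}^{\rho_i}\Big)+\sum_{i<j}\big(v_{ij}^{\rho_i}-v_{ij}^{\rho_j}\big).
\]
Telescope each term of the last sum along its segment, in steps of length at most one. The norms at neighbouring steps are uniformly equivalent, because $D$ is bounded.

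We have written $v$ as a sum of $O(\tau)$ elements of $\cS_1$. Each has $\|\cdot\|_\rho$ norm at most $C\tau^{M+1}\|v\|_\psi$, for some $\rho$ in the convex hull of the $\rho_i$. For such $\rho$ we have $\|\cdot\|_\psi\le\|\cdot\|_\rho$, so applying \eqref{eq:lin} to each term proves the bound. Exchanging $\gamma_1$ and $\gamma_2$ gives the bound for $T^{-1}$.
\end{proof}

\begin{lemma}\label{lem:runge}
Let $r\le1$ and $Q_r=\{|y-x|_\infty<r\}$. Let $g\in H^1(Q_{2r})$ solve the $\gamma_1$-equation, and let $\chi\in C_c^\infty(Q_{2r})$ equal one on $Q_r$, with $|\nabla\chi|\le C/r$. Then there is $v\in\cS_1$ with
\[
\|v-\chi g\|_\psi\le C\tau^Mr^{-1}e^{-\tau r}\|g\|_{H^1(Q_{2r})}.
\]
\end{lemma}

\begin{proof}
The function $\chi g$ solves the equation with source $\sum_i\ell_i$, where
\[
\ell_i(w)=\int\gamma_1\chi_i\nabla\chi\cdot(g\nabla w-w\nabla g).
\]
Since $\psi\ge\tau r$ where $\nabla\chi\ne0$, we have $|\ell_i(w)|\le Cr^{-1}e^{-\tau r}\|g\|_{H^1}\|w\|_{-\rho_i}$. Subtract from $\chi g$ the $2d$ functions given by \eqref{eq:solve}.
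\end{proof}

The next lemma is a three-annulus argument of the kind used by Simon \cite{Si}. Let $H_f(r)$ be the root mean square of $f$ on $B_r=B(0,r)$.

\begin{lemma}\label{lem:three}
For each integer $k\ge1$ there is $\vartheta>0$ with the following property. Let $f\in H^1(B_2)$ solve $\nabla\cdot(\gamma\nabla f)=0$, where $\sup\gamma\le(1+\vartheta)\inf\gamma$. Let $\varrho\le1$ be a power of two, and suppose that $f$ is orthogonal in $L^2(B_\varrho)$ to the harmonic polynomials of degree less than $k$. Then
\[
H_f(r)\le2^{1/2-k}H_f(2r),\qquad r=\varrho,2\varrho,\dots,1 .
\]
\end{lemma}

\begin{proof}
For harmonic $g$ we have $H_g(r)^2=\sum_jb_j^2r^{2j}$, with one term for each homogeneous component.

Suppose the case $r=\varrho$ fails along a sequence with $\vartheta\to0$. Rescale so that $r=1$, and normalise $H_f(2)=1$. A subsequence converges weakly in $L^2(B_2)$ and strongly in $L^2(B_1)$. The limit $g$ is harmonic and nonzero, has no components of degree below $k$, and satisfies $H_g(2)\le2^{k-1/2}H_g(1)$. This is impossible.

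Suppose next that the inequality holds at $r$ and fails at $2r$. The same procedure gives a harmonic $g$ on $B_4$ with $H_g(2)=1$, $H_g(1)\le2^{1/2-k}$ and $H_g(4)\le2^{k-1/2}$. Then equality holds in the Cauchy--Schwarz inequality $H_g(2)^2\le H_g(1)H_g(4)$. So $g$ is homogeneous, of degree $k-1/2$, which is again impossible.
\end{proof}

We now remove the polynomial loss from Lemma \ref{lem:local}.

\begin{proposition}\label{prop:zero}
Let $\eta=L^{-1/4}$. For all $x\in\R^d$ and $v\in\cS_1$,
\[
\int_{B(x,\eta)}w_v^2\le C\int_De^{-2|y-x|_\infty/\eta}\big(v^2+\eta^2|\nabla v|^2\big)\,\dee y .
\]
\end{proposition}

\begin{proof}
Given $x$ and $\tau$, write $\hat f(y)=f(x+y/\tau)$ and $\hat D=\tau(D-x)$, and set
\[
|f|_{z,\lambda}^2=\int_{\hat D}e^{-2\lambda|y-z|_\infty}\big(f^2+|\nabla f|^2\big)\,\dee y .
\]
Let $n(\tau)$ be the least constant such that $\|\hat w_v\|_{L^2(B_1)}\le n(\tau)|\hat v|_{0,1}$ for all $x$ and $v$. The left side vanishes for $|x|>2$. So Lemma \ref{lem:local} gives $n(\tau)\le C\tau^{M_1}$ for $1\le\tau\le L$, where $M_1=2M+3$.

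We must bound $n(L^{1/4})$. Suppose that it tends to infinity along a sequence of triples $(\gamma_1,\gamma_2,\eps)$. Then $L\to\infty$. All limits below are along subsequences, and we omit the index.

\emph{Step 1: choice of scale and centre.} Choose $\tau\in[L^{1/4},L]$ at which $n(\tau)\tau^{-2M_1}$ is at least half its supremum over this interval, and put $n=n(\tau)$. Then
\[
\tfrac12n(L^{1/4})\,(\tau/L^{1/4})^{2M_1}\le n\le C\tau^{M_1}.
\]
Hence $n\to\infty$, and eventually $\tau^2\le L$. Also $n(\lambda\tau)\le2\lambda^{2M_1}n$ for each fixed $\lambda\ge1$. Covering a unit ball by balls of radius $1/\lambda$, we obtain
\begin{equation}\label{eq:doubling}
\|\hat w_v/n\|_{L^2(B(z,1))}\le C_\lambda|\hat v|_{z,\lambda},\qquad z\in\R^d .
\end{equation}

Suppose $|\hat v|_{0,1}$ is bounded along the sequence. Then $\hat w_v/n$ is bounded in $L^2_{\rm loc}(\R^d)$. For $\varphi$ supported in a fixed ball of $\R^d$, \eqref{eq:w} gives
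\[
\Big|\int\hat\gamma_2\nabla(\hat w_v/n)\cdot\nabla\varphi\Big|\le\frac Cn\big(1+\eps e^{C\tau}\big)\|\varphi\|_{H^1}=o(1)\|\varphi\|_{H^1}.
\]
Since $\hat\gamma_2$ tends locally uniformly to a positive constant, $\hat w_v/n$ converges in $L^2_{\rm loc}$ to a function harmonic on all of $\R^d$.

Choose $x$ and $v^*$ with $|\hat v^*|_{0,1}=1$ and $\|\hat w_{v^*}/n\|_{L^2(B_1)}\ge1/2$. The corresponding harmonic limit is nonzero, so it vanishes on no open set. But $\hat w_{v^*}=0$ outside $\hat D$, and $D$ has uniform exterior cones. Therefore $\dist(0,\R^d\setminus\hat D)\to\infty$. For limit functions, $|\cdot|_{z,\lambda}$ is taken over $\R^d$.

\emph{Step 2: the limit operator.} For each harmonic polynomial $p$ there are $v_p\in\cS_1$ with $|\hat v_p-p|_{0,1}\to0$. To see this, take $r=(\log\tau)^2/\tau$, and let $g$ be the $\gamma_1$-solution in $Q_{2r}$ such that $\hat g=p$ on the boundary. The energy estimate bounds the $H^1$ norm of $\hat g-p$ by $C_pr^\beta(\log\tau)^{C_p}$, which tends to zero. Now apply Lemma \ref{lem:runge}; its error is smaller than every power of $\tau$.

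Choose $v_p$ on a basis and extend linearly. By a diagonal argument, $\hat w_{v_p}/n\to Ep$ for every $p$, where $E$ is linear and $Ep$ is harmonic on $\R^d$. By \eqref{eq:doubling} and the mean value property,
\[
|Ep(z)|\le C|p|_{z,1}.
\]
So $Ep$ has polynomial growth, and is a harmonic polynomial. Moreover $z\mapsto E[p(\cdot-z)](z)$ is a bounded polynomial, and hence constant. This says that $E$ commutes with translations.

Let $\mathcal H_j$ denote the homogeneous harmonic polynomials of degree $j$. Representing the functional $p\mapsto Ep(0)$ on each $\mathcal H_j$ in the inner product $(p,q)=(p(\partial)q)(0)$, we find
\[
E=\sum_{j\ge0}\sigma_j(\partial),\qquad\sigma_j\in\mathcal H_j .
\]

\emph{Step 3: $E$ is onto.} We first show that $E\ne0$. Take $\lambda=2\sqrt d$. The functions $\hat v^*$ converge in $C^1_{\rm loc}$ to a harmonic function $v^\infty$ with $|v^\infty|_{0,1}\le1$. The tails are uniformly small for the weight with parameter $\lambda$, so $|\hat v^*-v^\infty|_{0,\lambda}\to0$. The homogeneous components of $v^\infty$, and also their gradients, are orthogonal for the radial weight $e^{-2|y|}$. Hence some Taylor polynomial $p$ satisfies $C_\lambda|v^\infty-p|_{0,\lambda}<1/4$. Applying \eqref{eq:doubling} to $v^*-v_p$ gives $\|Ep\|_{L^2(B_1)}\ge1/4$.

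Let $\sigma_i$ be the first nonzero term. If $q\in\mathcal H_j$ is orthogonal to $\sigma_i(\partial)\mathcal H_{i+j}$, then $\sigma_iq$ is orthogonal to $\mathcal H_{i+j}$, and so is divisible by $|y|^2$. This polynomial is irreducible and divides no nonzero harmonic polynomial. Thus $q=0$, and $\sigma_i(\partial)\mathcal H_{i+j}=\mathcal H_j$. The later terms of $E$ map $\mathcal H_{i+j}$ into degrees below $j$. By induction on $j$, every harmonic polynomial lies in the range of $E$.

\emph{Step 4: contradiction with the bound for $T^{-1}$.} Fix an integer $k>4M_1+d$. Let $q_1,\dots,q_I$ be a basis of the harmonic polynomials of degree less than $k$, and choose $p_i$ with $Ep_i=q_i$. Let $\varrho$ be a power of two comparable to $\tau^{-1/2}$. There is a unit vector $(c_0,\dots,c_I)$ such that
\[
f=c_0+\frac1n\sum_{i=1}^Ic_iTv_{p_i}\in\cS_2
\]
has $\hat f$ orthogonal to all the $q_i$ in $L^2(B_\varrho)$. We may assume $c_i\to\bar c_i$. Then $\hat f\to q=\bar c_0+\sum\bar c_iq_i$ in $L^2_{\rm loc}$.

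Lemma \ref{lem:three} applies to $\hat f$, and gives $H_q(1)\le2^{1/2-k}H_q(2)$ in the limit. Since $q$ has degree less than $k$, this forces $q=0$. The $q_i$ are independent, so $\bar c_0\ne0$. Consequently the rescaling of $T^{-1}f=c_0+n^{-1}\sum c_iv_{p_i}$ converges uniformly on $B_1$ to a nonzero constant, and
\[
|\widehat{T^{-1}f}|_{0,\tau}\ge c\,\tau^{-d/2}.
\]

On the other hand, Lemma \ref{lem:three} gives $H_{\hat f}(\varrho)\le C\varrho^{k-1/2}$, and so $\|\hat f\|_{H^1(B_{\varrho/2})}\le C\varrho^k$. The complement of $B_{\varrho/2}$ contributes at most $e^{-c\sqrt\tau}|\hat f|_{0,1}$ to $|\hat f|_{0,\tau}$, and $|\hat f|_{0,1}\le C\tau^{M_1}$ by Lemma \ref{lem:local}. Hence $|\hat f|_{0,\tau}\le C\tau^{-k/2}$. Lemma \ref{lem:local} for $T^{-1}$, with parameter $\tau^2\le L$, now gives
\[
|\widehat{T^{-1}f}|_{0,\tau}\le C\tau^{2M_1-k/2}.
\]
The last two displays contradict the choice of $k$.
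\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $\eta=L^{-1/4}$ and $\zeta=1-\gamma_2/\gamma_1$. We show that $\zeta$ is nearly constant. Fix a small constant $r_0$. Let $\eta^{1/3}\le r\le r_0/8$, and let $x\in D$ satisfy $\dist(x,\partial D)\ge4r$.

We first construct $v^1,\dots,v^d\in\cS_1$ such that
\begin{equation}\label{eq:coord}
|\gamma_1\nabla v^i-\be_i|\le Cr^\beta\ \text{ on }B(x,3r),\qquad\|v^i\|_{H^1(D)}\le r^{-C}.
\end{equation}
The $\gamma_1$-solutions in $Q_{2r_0}$ with boundary values $y_i$ have gradients within $Cr_0^\beta$ of $\be_i$ at $x$. If $r_0$ is small, linear combinations $g^i$ of them satisfy $\gamma_1\nabla g^i(x)=\be_i$ and are bounded in $C^{1,\beta}(Q_{r_0})$. Apply Lemma \ref{lem:runge} with radius $r_0$, and with $\tau$ a large multiple of $\log(1/r)$. Then $v^i-g^i$ is a solution in $B(x,4r)$ with $H^1$ norm at most $r^{d+2}$, and \eqref{eq:coord} follows.

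Let $w=w_{v^i}$. Apply Proposition \ref{prop:zero} at each $x'\in B(x,2r)$ to $v^i-v^i(x')$. By \eqref{eq:coord},
\[
\int_{B(x',\eta)}w^2\le C\eta^{d+2}+Ce^{-cr/\eta}r^{-C}\le C\eta^{d+2}.
\]
Hence $\|w\|_{L^2(B(x,2r))}\le C\eta r^{d/2}$. Caccioppoli's inequality for \eqref{eq:w} then gives $\|\nabla w\|_{L^2(B(x,r))}\le Cr^{d/2}$.

Let $\phi_r$ be a mollifier supported in $B_r$, and test \eqref{eq:w} with $\varphi=\phi_r(x-\cdot)$. The boundary term vanishes. On the left, write $\gamma_2=\gamma_2*\phi_\eta+O(\eta^\beta)$, and integrate by parts in the first term using $|\nabla(\gamma_2*\phi_\eta)|\le C\eta^{\beta-1}$. This bounds the left side by $C\eta^\beta r^{-2}$. Since $v^i\in\cS_1$, the right side equals $\int(\zeta-\zeta(x))\gamma_1\nabla v^i\cdot\nabla\varphi$. By \eqref{eq:coord},
\begin{equation}\label{eq:grad}
|\nabla(\zeta*\phi_r)(x)|\le Cr^{\beta-1}\osc_{B(x,r)}\zeta+C\eta^\beta r^{-2}.
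\end{equation}

Let $\Omega(r)$ be the supremum of $\osc_{B(x,r)}\zeta$ over $x\in D$ with $\dist(x,\partial D)\ge4r$. Comparing $\zeta$ with $\zeta*\phi_r$ on a ball of radius $r^{1-\beta}$, we obtain from \eqref{eq:grad}, for small $r$,
\[
\Omega(r^{1-\beta})\le C\Omega(r)+C\eta^\beta r^{-2}.
\]
Start from $r=\eta^{\beta/3}$, where both terms are at most $Cr^\beta$. Iterate $j$ times, where $j$ is least with $(1-\beta)^j\le\beta/2$. For $R=r^{(1-\beta)^j}$ this gives $\Omega(R)\le Cr^\beta\le CR^2$.

Since $D$ is Lipschitz, any two of its points lie within $CR$ of the ends of a chain of $O(1/R)$ overlapping balls admissible for $\Omega(R)$. Thus $\osc_D\zeta\le CR^\beta$, and $\gamma_2=(b+O(R^\beta))\gamma_1$ for a constant $b$. Dirichlet's principle, applied to one fixed nonconstant boundary value, gives $b=1+O(R^\beta+\eps)$. Finally, $R^\beta$ is a negative power of $L$ with exponent depending only on $\beta$.
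\end{proof}

\subsection{Results From Section \ref{sec:prior}}

\subsubsection*{The conjugated operator}

Cutting off $\kappa$ changes only $m$, so we assume that $\kappa$ is supported in $B(0,1/2)$. After halving $\kappa$ and $m$, the conductivity is $e^{2(h+m)}$ with $h=\kappa*W$. Constants now depend only on $d$, $\alpha$ and $\kappa$.

Let $\rho=\tau\be_1$ with $\tau$ large. An event holds \emph{with overwhelming probability} if its complement has probability at most $C_k\tau^{-k}$ for every $k$.

Regard the restriction of $W$ to $[-\pi,\pi)^d$ as white noise on the torus $\mathbb T=\R^d/2\pi\mathbb Z^d$. This does not change $h$ on $D$. A radial partition of unity gives $\kappa=\sum_\lambda\kappa_\lambda$ over $\lambda=1,2,4,\dots$, where $\kappa_\lambda$ is smooth, is supported in $B(0,1/\lambda)$, and satisfies $|\nabla^i\kappa_\lambda|\le C\lambda^{d/2-\alpha+i}$ for $i\le2$. Put
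\[
h_<=\sum_{\lambda\le\tau}\kappa_\lambda*W,\qquad h_>=\sum_{\lambda>\tau}\kappa_\lambda*W,\qquad[h]=\|h_>\|_\infty+\tau^{-1}\|\nabla h_<\|_\infty .
\]
We identify $h$ with the pair $(h_<,h_>)$. By the Sobolev inequality on cubes of side $1/\lambda$,
\[
\big(\E\|\nabla^i(\kappa_\lambda*W)\|_\infty^q\big)^{1/q}\le C_q\lambda^{i-\alpha+d/q},\qquad i=0,1,\quad q>d .
\]
So $h\in C^{0,\beta}$ almost surely, and $[h]\le\tau^{-\alpha/2}$ with overwhelming probability.

We work with complex functions which are $2\pi$-antiperiodic in $x_1$ and $2\pi$-periodic in $x'=(x_2,\dots,x_d)$. Integrals over $\mathbb T$ are normalised, and $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. The functions $e_\xi=e^{i\xi\cdot x}$, $\xi\in\mathbb Z^d+\be_1/2$, form an orthonormal basis. Put $\cJ v=(v,\tau^{-1}\nabla v)$ and $b=\nabla h_<$, and define the bilinear form
\[
\fa(v,\varphi)=\int e^{2h_>}(\nabla-\tau\be_1-b)v\cdot(\nabla+\tau\be_1-b)\varphi=\tau^2\int A\cJ v\cdot\cJ\varphi .
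\]
The real matrix $A$ is a smooth function of $(h_>,b/\tau)$. A subscript $0$ refers to $h=0$. Thus $|A-A_0|\le C[h]$ when $[h]\le1$, and
\[
\fa_0(e_\xi,e_{-\xi})=p(\xi):=|\xi|^2-\tau^2+2i\tau\xi_1\ne0 .
\]
For a periodic Lipschitz function $g$, define the commutator $\mathfrak c_g(v,\varphi)=\fa(gv,\varphi)-\fa(v,g\varphi)$. It is linear in $A$, and the product rule gives
\begin{equation}\label{eq:comm}
\mathfrak c_g(v,\varphi)=\tau\int Z\cJ v\cdot\cJ\varphi,\qquad|Z|\le C|A||\nabla g| .
\end{equation}

Suppose that $\fa$ defines an isomorphism from $H^1$ to its dual. For $F\in L^2$ with values in $\mathbb C^{1+d}$, define
\[
GF=\tau\cJ v,\qquad\text{where }\ \fa(v,\varphi)=\int F\cdot\cJ\varphi\ \text{ for all }\varphi .
\]
The adjoint $G^*$ is the corresponding operator for the transposed form, in which $\be_1$ is replaced by $-\be_1$. Every estimate for $G$ below is also applied to $G^*$. Let $\omega_z(x)=\tau^{-1}+\dist_{\mathbb T}(x,z)$, and set
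\[
N(h)=\sup_z\max\{1,\|\omega_z^{-1}G\|,\|\omega_z^{-1}G^*\|\}.
\]
We put $N(h)=\infty$ if $G$ is undefined. Note that $\|G\|\le CN$ and $\|G\omega_z^{-1}\|\le N$.

Let $\Xi$ be the set of frequencies with $|\xi|_\infty\le2\tau$, and let $\Pi$ be the projection onto them. Define $N_\Pi$ like $N$, with $G\Pi$ and $G^*\Pi$ in place of $G$ and $G^*$.

\begin{lemma}\label{lem:det}
Suppose $[h]\le2\tau^{-\alpha/2}$ and $N=N(h)<\infty$.
\begin{enumerate}[(i)]
\item If $\|V\|_\infty N$ is below a small constant, the form $\fa+\tau\int V\cJ v\cdot\cJ\varphi$ is invertible. Its operator is $G(1+VG)^{-1}$, and its value of $N$ is at most $2N$.
\item $N\le2N_\Pi+C$.
\item $\|\omega_z^{-1}G\,\omega_z\omega_y^{-1}\|\le CN^2$ for all $y,z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is a Neumann series.

For (ii), use $G=G_0-\tau G(A-A_0)G_0$. From the symbol, $\|G_0(1-\Pi)\|\le C/\tau$. Since $\omega_z^{-1}\le\tau$, we get $\|\omega_z^{-1}G(1-\Pi)\|\le C+C\tau^{-\alpha/2}N$. The last term can be absorbed.

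For (iii), let $GF=\tau\cJ v$. By \eqref{eq:comm} and $|\nabla\omega_z|\le1$,
\[
\fa(\omega_zv,\varphi)=\int(\omega_zF+F')\cdot\cJ\varphi,\qquad|F'|\le\tau^{-1}|F|+C|GF| .
\]
Thus $G(\omega_zF)=\tau\cJ(\omega_zv)-GF'$, and $|\tau\cJ(\omega_zv)|\le2\omega_z|GF|$. It follows that
\[
\|\omega_z^{-1}G\omega_zF\|\le CN\big(\|GF\|+\tau^{-1}\|F\|\big).
\]
Replace $F$ by $\omega_y^{-1}F$.
\end{proof}

\subsubsection*{The self-improving estimate}

The noncommutative Khintchine inequality \cite{LPP}, in its Gaussian form, bounds the Schatten norm of a Gaussian integral of operators. For $2\le q<\infty$,
\[
\Big(\E\Big\|\int X_yW(\dee y)\Big\|_{S_q}^q\Big)^{1/q}\le C_q\max\Big\{\Big\|\Big(\int X_y^*X_y\,\dee y\Big)^{1/2}\Big\|_{S_q},\Big\|\Big(\int X_yX_y^*\,\dee y\Big)^{1/2}\Big\|_{S_q}\Big\}.
\]
Suppose that $X_y=X_y\Pi$, and that both integrals on the right have operator norm at most $\Sigma^2$. They have the same trace, which is at most $C\tau^d\Sigma^2$. Hence
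\begin{equation}\label{eq:nck}
\Big(\E\Big\|\int X_yW(\dee y)\Big\|^q\Big)^{1/q}\le C_q\tau^{d/q}\Sigma .
\end{equation}

\begin{proposition}\label{prop:boot}
Let $\tau$ be large and $t\in[0,1]$. If $\PP(N(th)\le\tau^{\alpha/20})\ge3/4$, then $N(th)\le C\log\tau$ with overwhelming probability. All constants are independent of $t$. Moreover $N(0)\le C\log\tau$.
\end{proposition}

\begin{proof}
The kernel $t\kappa$ satisfies the same bounds as $\kappa$, so we write $h$ for $th$. Put $N_0=\tau^{\alpha/20}$, $\delta=\tau^{-\alpha/4}$ and $F_\xi=(e_\xi,0)$.

\emph{Step 1: the derivative of $G$.} Fix $h$ with $[h]\le2\tau^{-\alpha/2}$ and $N\le4N_0$. If the derivative of $\fa$ in some direction is $\tau\int V\cJ v\cdot\cJ\varphi$, then that of $G$ is $-GVG$. A variation $k$ of $h_>$ gives $V=2\tau kA$. For a variation $k$ of $h_<$, the terms containing $\tau\be_1$ cancel, and the derivative of $\fa$ is
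\begin{equation}\label{eq:low}
\begin{split}
-\int e^{2h_>}\nabla k\cdot\big(\nabla(v\varphi)-2bv\varphi\big)
={}&\int\big(\Delta k+2e^{2h_>}b\cdot\nabla k\big)v\varphi\\
&-\int(e^{2h_>}-1)\nabla k\cdot\nabla(v\varphi).
\end{split}
\end{equation}
The right side defines $V$, linear in $k$, with $|V|\le C(\tau^{-1}|\Delta k|+\tau^{-\alpha/2}|\nabla k|)$.

Let $V_{\lambda,y}$ correspond to $k=\kappa_\lambda(\cdot-y)$. On its support $\omega_y\le2/\min\{\lambda,\tau\}$. So, both for $\lambda\le\tau$ and for $\lambda>\tau$,
\[
|V_{\lambda,y}|\le C(\tau\lambda)^{-\alpha/2}\,\omega_y^{-1}\phi_y,\qquad\phi_y=\lambda^{d/2}\mathbf 1_{B(y,1/\lambda)}.
\]
Note that $\int\|\phi_yF\|^2\,\dee y\le C\|F\|^2$.

Put $X_y=\omega_z^{-1}GV_{\lambda,y}G\Pi$. Lemma \ref{lem:det}(iii) gives the first of the following bounds, and the definition of $N$ gives the other two:
\begin{align*}
\|X_yF\|&\le C(\tau\lambda)^{-\alpha/2}N^2\,\|\phi_y\,\omega_z^{-1}G\Pi F\|,\\
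\|X_y^*F\|&\le C(\tau\lambda)^{-\alpha/2}N\,\|\phi_y\,G^*\omega_z^{-1}F\|,\\
\|GV_{\lambda,y}GF_\xi\|&\le C(\tau\lambda)^{-\alpha/2}N\,\|\phi_y\,GF_\xi\| .
\end{align*}
Square these and integrate in $y$. The first two show that \eqref{eq:nck} applies with $\Sigma=C(\tau\lambda)^{-\alpha/2}N^3$. The third bounds the second moment of a Gaussian vector in $L^2$, and hence all its moments.

Let $\dot G$ be the derivative of $G$ in the direction of an independent copy of the field. Summing over $\lambda$, we obtain
\begin{equation}\label{eq:deriv}
\big(\E\|\omega_z^{-1}\dot G\Pi\|^q\big)^{1/q}+\frac{\big(\E\|\dot GF_\xi\|^q\big)^{1/q}}{\|GF_\xi\|}\le C_q\tau^{d/q-7\alpha/20}.
\end{equation}

\emph{Step 2: comparison of two samples.} Let $h'$ be an independent copy of $h$, and put $h_\theta=h\cos\theta+h'\sin\theta$. For each $\theta$, the fields $h_\theta$ and $\partial_\theta h_\theta$ are independent copies of $h$. Write $G_\theta=G(h_\theta)$, and let $\mathcal A_\theta$ be the event that $[h_\theta]\le2\tau^{-\alpha/2}$ and $N(h_\theta)\le4N_0$.

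Apply \eqref{eq:deriv} conditionally on $h_\theta$. There are $O(\tau^d)$ frequencies in $\Xi$. Up to a factor of two, the supremum over $z$ may be taken over a net of $O(\tau^d)$ points. Since $7\alpha/20>\alpha/4$, the inequalities of Minkowski and Markov, with $q$ large, show that with overwhelming probability
\begin{equation}\label{eq:path}
\int_0^{\pi/2}\mathbf 1_{\mathcal A_\theta}\Big(\sup_z\|\omega_z^{-1}\partial_\theta G_\theta\Pi\|+\max_{\xi\in\Xi}\frac{\|\partial_\theta G_\theta F_\xi\|}{\|G_\theta F_\xi\|}\Big)\,\dee\theta\le\delta .
\end{equation}
Let $\mathcal B$ be the event that this holds for both $G$ and $G^*$, and that $[h],[h']\le\tau^{-\alpha/2}$. Its probability has been bounded without using the hypothesis of the proposition.

Suppose $\mathcal B$ occurs and $N(h)\le N_0$. By Lemma \ref{lem:det}(i), $N(h_\theta)$ varies continuously until it first reaches $4N_0$. Up to that time, \eqref{eq:path} and Lemma \ref{lem:det}(ii) give $N(h_\theta)\le2(N_0+\delta)+C<4N_0$. So the level is never reached. Integrating \eqref{eq:path}, with Gronwall's inequality for the second term, we find that $N(h')\le4N_0$ and
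\begin{equation}\label{eq:close}
\|\omega_z^{-1}(G(h')-G(h))\Pi\|\le C\delta,\qquad\|(G(h')-G(h))F_\xi\|\le C\delta\|G(h')F_\xi\|
\end{equation}
for all $z$ and all $\xi\in\Xi$.

\emph{Step 3: averaging.} The event $\mathcal E=\{[h]\le\tau^{-\alpha/2},\ N(h)\le N_0\}$ has probability at least $1/2$. Let $\bar G=\E[G\,|\,\mathcal E]$. The law of $h$ and the event $\mathcal E$ are translation invariant. Hence $\bar G=\tau\cJ\bar R\cJ^*$, where $\bar R$ is a scalar Fourier multiplier, with symbol $\bar r_\xi$ say.

The coefficients are real, so $\bar r_{-\xi}$ is the complex conjugate of $\bar r_\xi$. The law and the event are also invariant under $(x_1,x')\mapsto(x_1,-x')$. Therefore
\begin{equation}\label{eq:sym}
|\bar r_{\xi^*}|=|\bar r_\xi|,\qquad\xi^*=(-\xi_1,\xi').
\end{equation}

Call $h'$ \emph{good} if $\PP(\mathcal B^c\,|\,h')\le\tau^{-3}$. By Markov's inequality this holds with overwhelming probability. A good $h'$ has $[h']\le\tau^{-\alpha/2}$ and $N(h')\le4N_0$. Testing the equation with $e_{-\xi}$ shows that $\|G(h')F_\xi\|\ge c/\tau$ for $\xi\in\Xi$. Now average \eqref{eq:close} over $h\in\mathcal E$. The exceptional values of $h$ contribute $O(N_0\tau^{-3})$, which is smaller than $\delta/\tau$. So \eqref{eq:close} holds with $\bar G$ in place of $G(h)$, for every good $h'$.

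\emph{Step 4: the symbol.} Fix a good $h'$, and let $\fa$ be its form. For $\xi\in\Xi$ define $v_\xi$, $v_\xi'$ and $r_\xi$ by
\[
\fa(v_\xi,\varphi)=\int e_\xi\varphi,\qquad\fa(\varphi,v'_\xi)=\int e_{-\xi}\varphi,\qquad r_\xi=\fa(v_\xi,v'_\xi)=\int v_\xi e_{-\xi}=\int v'_\xi e_\xi .
\]
Step 3 says that $\|\cJ(v_\xi-\bar r_\xi e_\xi)\|\le C\delta\|\cJ v_\xi\|$, and similarly for $v'_\xi$. Hence $r_\xi=\bar r_\xi(1+O(\delta))\ne0$, and
\[
\|\cJ(v_\xi/r_\xi-e_\xi)\|+\|\cJ(v'_\xi/r_\xi-e_{-\xi})\|\le C\delta .
\]
Put $\sigma_\xi=1/(\tau r_\xi)$. From $\fa(v_\xi,e_{-\xi})=1$ we get
\begin{equation}\label{eq:crude}
\sigma_\xi=p(\xi)/\tau+O(\delta\tau).
\end{equation}

The increments of $\sigma$ satisfy a much better estimate. Let $\xi,\nu\in\Xi$ with $|\nu-\xi|=1$, and let $g=e^{i(\nu-\xi)\cdot x}$. The definitions give the exact identity
\[
\mathfrak c_g(v_\xi,v'_\nu)=r_\xi-r_\nu .
\]
For the free form, $\mathfrak c_g(e_\xi,e_{-\nu})=p(\nu)-p(\xi)$. Divide the identity by $\tau r_\xi r_\nu$, and use \eqref{eq:comm} together with $|A-A_0|\le C\delta$. This gives
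\begin{equation}\label{eq:ward}
\sigma_\nu-\sigma_\xi=\frac{p(\nu)-p(\xi)}\tau+O(\delta).
\end{equation}
Summing \eqref{eq:ward} from $\xi^*$ to $\xi$ gives $\sigma_\xi-\sigma_{\xi^*}=4i\xi_1+O(\delta|\xi_1|)$. By \eqref{eq:sym} we have $|\sigma_{\xi^*}|\le2|\sigma_\xi|$. We conclude that
\begin{equation}\label{eq:gap}
|\sigma_\xi|\ge|\xi_1|\ge1/2 .
\end{equation}

\emph{Step 5: the bound for $\bar G$.} We claim that for every lattice cube $Q$ of side $\lambda\le\tau$,
\begin{equation}\label{eq:cube}
\sum_{\xi\in Q\cap\Xi}|\sigma_\xi|^{-2}\le C\lambda^{d-2}\log\tau .
\end{equation}
If $|\xi'|\le\tau/2$, then $|p(\xi)|\ge\tau^2/2$, and $|\sigma_\xi|\ge\tau/4$ by \eqref{eq:crude}. Such points contribute at most $C\lambda^d\tau^{-2}$. Every other point has $\pm\xi_i\ge\tau/(2\sqrt d)$ for some $i\ge2$ and some sign. Along a lattice line in direction $\be_i$ within that region, \eqref{eq:ward} shows that $\operatorname{Re}\sigma$ is monotone, with increments bounded away from zero. With \eqref{eq:gap}, the sum along the line is at most
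\[
C\sum_{j\ge0}\frac1{j^2+\xi_1^2}\le\frac C{|\xi_1|}.
\]
Summing over the lines which meet $Q$ proves \eqref{eq:cube}.

For dyadic $\lambda\le\tau$, let $\chi_\lambda(x)$ be the average of $e^{i\nu\cdot(x-z)}$ over $\nu\in\{0,\dots,\lambda-1\}^d$. Each Fourier coefficient of $\chi_\lambda\bar G\Pi F$ is an average over a cube of side $\lambda$. On $\Xi$, the symbol of $\bar G$ is $O(|\sigma_\xi|^{-1})$. So the Cauchy--Schwarz inequality and \eqref{eq:cube} give
\[
\|\chi_\lambda\bar G\Pi F\|^2\le C\lambda^{-2}\log\tau\,\|F\|^2 .
\]
We have $\chi_1=1$, and $|\chi_\lambda|\ge1/2$ within distance $c/\lambda$ of $z$. Hence $\omega_z^{-2}\le C\sum_{\lambda\le\tau}\lambda^2|\chi_\lambda|^2$, and $\|\omega_z^{-1}\bar G\Pi\|\le C\log\tau$.

By Step 3 and Lemma \ref{lem:det}(ii), $N(h')\le C\log\tau$ for every good $h'$. This proves the first assertion. Step 5 with $\sigma=p/\tau$ gives $N(0)\le C\log\tau$.
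\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Move $t$ from $0$ to $1$ in steps of length at most $1/\tau$. If $[h]\le\tau^{-\alpha/2}$, each step perturbs the form by a term with $\|V\|_\infty\le C\tau^{-\alpha/2}$. By Lemma \ref{lem:det}(i), the conclusion of Proposition \ref{prop:boot} at one step implies its hypothesis at the next. The failure probabilities do not accumulate, since that hypothesis asks only for probability $3/4$. Thus $[h]\le\tau^{-\alpha/2}$ and $N(h)\le C\log\tau$ with overwhelming probability.

Assume that this event occurs. Cut off $m$ outside $B(0,1)$ so that it is supported in $B(0,2)$, and replace $h_<$ by $h_<+m$. The form changes by \eqref{eq:low} with $k=m$, plus $\int e^{2h_>}|\nabla m|^2v\varphi$. This is a perturbation with $\|V\|_\infty\le C_m\tau^{-\alpha/2}$. So, once $\tau$ is large in terms of $\|m\|_{C^2}$, the new form $\tilde\fa$ satisfies
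\[
\|\cJ v\|\le C\tau^{-1}\log\tau\ \sup_{\|\cJ\varphi\|\le1}|\tilde\fa(v,\varphi)| .
\]
Given $w\in H_0^1(D)$, take $v=e^{\tau x_1+h_<+m}w$, extended by zero to the cube. Put $\tilde\varphi=e^{\tau x_1-h_<-m}\varphi$. Then
\[
\tilde\fa(v,\varphi)=(2\pi)^{-d}\int_De^{2(h+m)}\nabla w\cdot\nabla\tilde\varphi .
\]
Also $\|w\|_{-\rho}\le C'\tau\|\cJ v\|$ and $\|\tilde\varphi\|_\rho\le C'\tau\|\cJ\varphi\|$, where $C'$ depends only on $\|h\|_{L^\infty(D)}$ and $\|m\|_{C^1}$. This proves \eqref{eq:carl} for $\rho=\tau\be_1$, with $M=2$.

Since $\kappa$ is radial, the same argument applies to any large $\rho$, using a rotated cube. The failure probabilities are summable over $\rho\in\mathbb Z^d$, and the events do not depend on $m$. By the Borel--Cantelli lemma, almost surely, \eqref{eq:carl} holds for every $m$ and all sufficiently large $\rho\in\mathbb Z^d$. For bounded $\rho$ it follows from Poincar\'e's inequality, on taking $v$ proportional to $w$. Finally, moving $\rho$ to a nearest lattice point changes the norms by bounded factors. If $\kappa=0$, all these constants are uniform over bounded sets of $m$.
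\end{proof}

\subsubsection*{Inclusions}

\begin{proof}[Proof of Theorem \ref{thm:incl}]
Almost surely each $e^{u_i}$ is tempered on $D$, and hence on every subdomain. Conditioning on $a$ shows that, almost surely, $e^{u_i}\ne\gamma_0$ on a dense subset of $\partial A_i(a)$. Take two states with these properties and with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. Write $A^1,A^2$ for their unions of inclusions. Let $U$ be the component of $D\setminus\overline{A^1\cup A^2}$ adjacent to $\partial D$. Since $\gamma_0$ is Lipschitz, a solution in $U$ with zero Cauchy data on $\partial D$ vanishes in $U$ \cite[Section 17.2]{Ho}.

For a $\gamma_2$-solution $v$ in $D$, Dirichlet's principle and its dual place $\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})v,v\rangle=0$ between two integrals:
\begin{equation}\label{eq:mono}
\int\frac{\gamma_2}{\gamma_1}(\gamma_1-\gamma_2)|\nabla v|^2\le0\le\int(\gamma_1-\gamma_2)|\nabla v|^2 .
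\end{equation}
These inequalities also hold for the Dirichlet Green function $g_z$ of $\gamma_2$ with pole $z\in U$. Indeed, suppose $F\in L^2(A^1\cup A^2;\R^d)$ is orthogonal to the gradients of all solutions. The solution $\varphi\in H_0^1(D)$ of $\nabla\cdot(\gamma_2\nabla\varphi)=\nabla\cdot F$ then has zero Cauchy data, so $\int F\cdot\nabla g_z=\varphi(z)=0$. Thus $\nabla g_z$ is a limit of gradients of solutions in $L^2(A^1\cup A^2)$.

Suppose $A^1\ne A^2$. If $\partial U\cap D$ were contained in $\partial A^1\cap\partial A^2$, connectedness would give $U=D\setminus\overline{A^j}$ for both $j$. So, after relabelling, there is a point $x\in\partial U\cap\partial A^1$ outside $\overline{A^2}$. Nearby points of $\partial A^1$ have the same property. We may therefore assume that $\gamma_1-\gamma_2$ has one sign, and is bounded away from zero, on $A^1$ near $x$.

Let $z\to x$ within $U$. The energy of $g_z$ stays bounded away from $x$. Its energy on $A^1$ tends to infinity, by the Sobolev--Poincar\'e inequality, because $g_z$ is comparable to $|\cdot-z|^{2-d}$ there \cite{LSW}. Hence the two integrals in \eqref{eq:mono} diverge with the same sign. This is a contradiction, so $A^1=A^2=:A$, and the geometric parameters agree.

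Solutions with equal boundary values now agree on $U=D\setminus\overline A$, and so have equal Cauchy data on $\partial A$. The restrictions of $\gamma_2$-solutions in $D$ are dense among the $\gamma_2$-solutions in $H^1(A)$. Indeed, as above, a functional annihilating these restrictions has the form $v\mapsto\int_A\gamma_2\nabla\varphi\cdot\nabla v$ with $\varphi\in H^1_0(A)$. Therefore the Dirichlet-to-Neumann maps agree on each component of $A$, and Theorem \ref{thm:stab} gives $\gamma_1=\gamma_2$ there.
\end{proof}

\subsection{Results From Section \ref{sec:post}}

\begin{proof}[Proof of Theorem \ref{thm:post}]
Draw $z'$ from $\mu^y$, conditionally independently of $z$. Then $(z',y)$ has the same law as $(z,y)$. Since $\E\,\mu^y(B^\delta(z))=\PP(z'\in B^\delta(z))$, it suffices to show that this probability tends to one. Fix $\theta>0$.

(i) By Theorem \ref{thm:random} there is $K$ such that $\gamma$ and $\gamma'$ both lie in $\cT(\alpha/2,K,2)$ with probability at least $1-\theta$. Both $\|y-\Lambda_\gamma\|_*$ and $\|y-\Lambda_{\gamma'}\|_*$ have the law of $\eps\|\eta\|_*$. So $\|\Lambda_\gamma-\Lambda_{\gamma'}\|_*\le\sqrt\eps$ with probability tending to one. Apply Theorem \ref{thm:stab}, and halve its exponent to absorb the constant. The exponent does not depend on $K$, so we may let $\theta\to0$.

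(ii) By Theorem \ref{thm:stab} with Theorem \ref{thm:random}, or by Theorem \ref{thm:incl}, the sequence $(\mathcal G_j)$ is injective on a set of full measure. By Lusin's theorem, this set has a compact subset $\mathcal K$ of measure at least $1-\theta$ on which every $\mathcal G_j$ is continuous. By compactness there are $J_0$ and $\theta'>0$ such that two points of $\mathcal K$ are within $\delta$ of each other whenever their first $J_0$ measurements differ by less than $\theta'$.

For $j\le J_0\le J$, both $y_j-\mathcal G_j(z)$ and $y_j-\mathcal G_j(z')$ have law $N(0,\eps^2)$. Hence $\liminf\PP(z'\in B^\delta(z))\ge1-2\theta$. Let $\theta\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} K.~Abraham and R.~Nickl. On statistical Calder\'on problems. \emph{Math. Stat. Learn.}, 2:165--216, 2019.
\bibitem{Al} G.~Alessandrini. Stable determination of conductivity by boundary measurements. \emph{Appl. Anal.}, 27:153--172, 1988.
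\bibitem{AP} K.~Astala and L.~P\"aiv\"arinta. Calder\'on's inverse conductivity problem in the plane. \emph{Ann. of Math.}, 163:265--299, 2006.
\bibitem{BDH} A.~Black, R.~Drogin and F.~Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. Preprint, 2025.
\bibitem{Ca} A.~P. Calder\'on. On an inverse boundary value problem. In \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, 65--73. Rio de Janeiro, 1980.
\bibitem{CR} P.~Caro and K.~M. Rogers. Global uniqueness for the Calder\'on problem with Lipschitz conductivities. \emph{Forum Math. Pi}, 4:e2, 2016.
\bibitem{CJLT2} L.~Chen, Y.~Jiang, H.~Liu and L.~Tao. Determining Schr\"odinger potentials on Riemannian manifolds. arXiv:2609.18711, 2026.
\bibitem{CJLT} L.~Chen, Y.~Jiang, H.~Liu and L.~Tao. Revisiting the borderline between visibility and invisibility in the Calder\'on problem. arXiv:2612.17170, 2026.
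\bibitem{Do} J.~L. Doob. Application of the theory of martingales. In \emph{Le Calcul des Probabilit\'es et ses Applications}, 23--27. CNRS, 1949.
\bibitem{DS} M.~M. Dunlop and A.~M. Stuart. MAP estimators for piecewise continuous inversion. \emph{Inverse Problems}, 32:105003, 2016.
\bibitem{Eh} L.~Ehrenpreis. \emph{Fourier Analysis in Several Complex Variables}. Wiley, 1970.
\bibitem{EY} L.~Erd\H{o}s and H.-T. Yau. \emph{A Dynamical Approach to Random Matrix Theory}. AMS, 2017.
\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\bibitem{HT} B.~Haberman and D.~Tataru. Uniqueness in Calder\'on's problem with Lipschitz conductivities. \emph{Duke Math. J.}, 162:497--516, 2013.
\bibitem{Ha} P.~H\"ahner. A periodic Faddeev-type solution operator. \emph{J. Differential Equations}, 128:300--308, 1996.
\bibitem{Ho} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.
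\bibitem{Ik} M.~Ikehata. Reconstruction of the shape of the inclusion by boundary measurements. \emph{Comm. Partial Differential Equations}, 23:1459--1474, 1998.
\bibitem{Is} V.~Isakov. On uniqueness of recovery of a discontinuous conductivity coefficient. \emph{Comm. Pure Appl. Math.}, 41:865--877, 1988.
\bibitem{LLS} M.~Lassas, T.~Liimatainen and M.~Salo. The Poisson embedding approach to the Calder\'on problem. \emph{Math. Ann.}, 377:19--67, 2020.
\bibitem{LSW} W.~Littman, G.~Stampacchia and H.~F. Weinberger. Regular points for elliptic equations with discontinuous coefficients. \emph{Ann. Scuola Norm. Sup. Pisa (3)}, 17, 1963.
\bibitem{Liu} M.~Liu. Boundary measurements and unique continuation for scalar H\"older conductivities. arXiv:2612.10207, 2026.
\bibitem{LPP} F.~Lust-Piquard and G.~Pisier. Non commutative Khintchine and Paley inequalities. \emph{Ark. Mat.}, 29:241--260, 1991.
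\bibitem{Ma} N.~Mandache. Exponential instability in an inverse problem for the Schr\"odinger equation. \emph{Inverse Problems}, 17:1435--1444, 2001.
\bibitem{OA1} OpenAI. Nonuniqueness for bounded measurable scalar conductivities in three dimensions. Preprint, github.com/openai/math, 2026.
\bibitem{OA2} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch. Preprint, github.com/openai/math, 2026.
\bibitem{PPU} L.~P\"aiv\"arinta, A.~Panchenko and G.~Uhlmann. Complex geometrical optics solutions for Lipschitz conductivities. \emph{Rev. Mat. Iberoamericana}, 19:57--72, 2003.
\bibitem{Pi} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206. Springer, 1986.
\bibitem{Si} L.~Simon. Isolated singularities of extrema of geometric variational problems. In \emph{Harmonic Mappings and Minimal Immersions}, Lecture Notes in Math. 1161. Springer, 1985.
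\bibitem{SU} J.~Sylvester and G.~Uhlmann. A global uniqueness theorem for an inverse boundary value problem. \emph{Ann. of Math.}, 125:153--169, 1987.
\end{thebibliography}

\end{document}
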